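\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm}

\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\rem}{\mathrm{Rm}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\dv}{\mathrm{div}_f}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}

\title{Generic limiting behaviour of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}[theorem]

\begin{document}

\maketitle

\begin{abstract}
We study the Ricci flow on a closed manifold near a finite singular
time, with no assumption on the curvature. We prove that a singularity
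with a linearly unstable limit soliton can be perturbed away, unless
one of its limit solitons splits or is Ricci flat: after one
arbitrarily small change of the metric at a late time, every nearby
singularity has strictly larger entropy. The solitons may be singular,
noncompact and nonunique. In dimension four the only exceptions are
cylinders and flat cones. In every dimension, as long as the rescaled
diameter stays bounded, finitely many such changes bring the limit
arbitrarily close to a stable soliton.
\end{abstract}

\begin{section}{Introduction}

Let $g(t)$ be a solution of Hamilton's Ricci flow
$\frac{d}{dt}g=-2\ric$ on a closed connected manifold $M^n$, which
becomes singular at a finite time $T$. Dividing the metric by $T-t$
and taking $-\log(T-t)$ as the new time turns it into a $\tau$-flow
$\frac{d}{dt}g=-2\ric+\frac1\tau g$ with $\tau=1$, which exists
forever. Our starting point is the following result of \cite{sesum}.

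\begin{theorem}[Sesum]
A $\tau$-flow on a closed manifold whose curvature and diameter remain
bounded subconverges to a shrinking Ricci soliton along any sequence
of times tending to infinity.
\end{theorem}

This limit is now known to be unique \cite{ache,sunwang}. Naber
\cite{naber} and Enders, M\"uller and Topping \cite{emt} removed the
diameter bound, and Bamler \cite{bamler1,bamler2,bamler3} removed both
hypotheses. In his theory the flow has a set of {\it terminal points}
$z$ at time $T$. Each has an entropy $\theta(z)\le0$, and the
rescalings around $z$ subconverge to shrinking solitons of entropy
$\theta(z)$, the {\it tangent flows} at $z$. These can be noncompact,
and they can be singular \cite{ltz,stolarski}. Uniqueness has been
extended to cylinders over Einstein manifolds and to asymptotically
conical solitons \cite{li,lyz}, but it is not known in general.

To use these results one has to know which solitons cannot be avoided.
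The expectation, going back to Hamilton and to Cao, Hamilton and
Ilmanen \cite{chi}, is that the solitons which are unstable for
Perelman's entropy disappear under small perturbations. Our goal is to
prove this without curvature assumptions, for perturbations of the
kind that Colding and Minicozzi \cite{cm} introduced for the mean
curvature flow.

An {\it $\epsilon$-perturbation} of $g$ is a maximal Ricci flow
$g'(t)$, $t\in[t_0,T')$, with $T-\epsilon<t_0<T$ and
$$(T-t_0)^{l/2}\,|\nabla^l(g'(t_0)-g(t_0))|_{g(t_0)}\le\epsilon,
\qquad 0\le l\le 1/\epsilon .$$
We say that $z$ {\it can be perturbed away} if there is $\rho>0$ with
the following property. For every $\epsilon>0$ there are $c>0$ and an
$\epsilon$-perturbation $g'$ such that
$$\theta(z')\ge\theta(z)+c$$
for all terminal points $z'$ of $g'$ that are $\rho$-close to $z$.
Closeness refers to a parabolic neighbourhood of $z$ that extends to
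time $T+\rho^2$; see Definition \ref{def-close}. In particular, none
of the tangent flows at $z$ can reappear in this neighbourhood, whose
size does not depend on $\epsilon$.

\begin{theorem}[Main Theorem]
\label{thm-main}
Let $z$ be a terminal point of a Ricci flow on a closed manifold.
Assume that no tangent flow at $z$ splits or is Ricci flat. If one
tangent flow at $z$ is linearly unstable, then $z$ can be perturbed
away.
\end{theorem}

In dimension four the exceptions are explicit, and we get a statement
about all singularities.

\begin{theorem}
\label{thm-four}
Let $n=4$. If a terminal point cannot be perturbed away, then either
all its tangent flows are linearly stable, or one of them is a flat
cone or a quotient of $S^3\times\mathbb R$ or $S^2\times\mathbb R^2$.
\end{theorem}

If we keep Sesum's diameter bound and drop only her curvature bound,
the perturbations can be repeated and the process stops.

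\begin{theorem}
\label{thm-compact}
Let $g(t)$ be a Ricci flow on a closed manifold with a finite singular
time, and let $D,\epsilon>0$. Finitely many successive
$\epsilon$-perturbations lead to a flow $g'$ with a finite singular
time $T'$ for which one of the following holds.
\begin{enumerate}
\item $\diam(M,g'(t))>D\sqrt{T'-t}$ at times arbitrarily close to $T'$.
\item Every tangent flow of $g'$ is within $\mathbb F$-distance
$\epsilon$ of a linearly stable limit soliton.
\end{enumerate}
\end{theorem}

The closest earlier result for the Ricci flow that we know is due to
Kr\"oncke \cite{kroncke}: a smooth compact shrinker which is not a
local maximum of the entropy is dynamically unstable. Theorem
\ref{thm-compact} is the counterpart of the theorem on generic compact
singularities in \cite{cm}. For hypersurfaces one can even perturb the
initial data \cite{ccms}, by means of an avoidance principle that the
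Ricci flow lacks.

In our situation there is no description of the flow near the singular
set of the soliton or near its infinity, so we cannot follow an
unstable mode in time. Instead we bound the entropy of the perturbed
metric from below, for all nearby base points and scales at once. The
base points are located by a form of the cone splitting principle of
\cite{cheegernaber,bamler3}. The second variation of \cite{chi,caozhu}
is then justified on the singular soliton, using the inequalities of
Hein and Naber \cite{heinnaber} together with Bamler's heat kernel
bound.

Two things are not achieved here. We do not settle the uniqueness of
general tangent flows. Also, our perturbations are made at a late
time, so we do not obtain a statement about generic initial metrics.

Section 2 collects the results that we quote. In Section 3 we prove
Theorem \ref{thm-main}, and in its last subsection we deduce Theorems
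\ref{thm-four} and \ref{thm-compact}.

\end{section}

\begin{section}{Preliminaries}

We regard Perelman's functional as a function of a probability measure
$m=u^2dV_g$,
\begin{equation}
\label{eq-W}
\W(g,m,\tau)=\int\big[\tau(4|\nabla u|^2+Ru^2)-u^2\log u^2\big]dV_g
-\frac n2\log(4\pi\tau)-n .
\end{equation}
A {\it conjugate heat flow} is a family of probability measures $m_t$
whose densities solve $\partial_tv=-\Delta v+Rv$.

\begin{theorem}[Perelman \cite{perelman}]
If $m_t=(4\pi(a-t))^{-n/2}e^{-f}dV$ is a conjugate heat flow, then
\begin{equation}
\label{eq-mono}
\frac d{dt}\W(g(t),m_t,a-t)=2(a-t)\int\Big|\ric+\nabla^2f-
\frac{g}{2(a-t)}\Big|^2dm_t .
\end{equation}
\end{theorem}

A {\it terminal point} $z$ at time $T$ is a conjugate heat flow
$(\nu_t)_{t<T}$ that is a limit of conjugate heat kernels based at
points $(x_j,t_j)$ with $t_j\nearrow T$. Its entropy is
$\theta(z)=\lim_{t\to T}\W(g(t),\nu_t,T-t)\le0$.

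Let $d_t$ be the $W_1$-Wasserstein distance of $g(t)$, and let
$\var(m)=\iint d^2\,dm\,dm$. By \cite[Sections 2 and 3]{bamler1},
there is a constant $H_n$ such that $d_t(m_t,m'_t)$ and
$\var(m_t)+H_nt$ are nondecreasing along conjugate heat flows. Let
$\Phi$ be the standard normal distribution function. By
\cite[Theorem 4.1]{bamler1}, if $0<v<1$ solves the heat equation on
$(s,t]$, then $\Phi^{-1}(v(t))$ is $(2(t-s))^{-1/2}$-Lipschitz.

Now let $m$ be the measure at time $t$ of a conjugate heat kernel or a
terminal point based at time $t+\tau$. Then
\begin{gather}
\var(m)\le H_n\tau,\label{eq-var}\\
\int\psi^2dm-\Big(\int\psi\,dm\Big)^2\le2\tau\int|\nabla\psi|^2dm,
\label{eq-poincare}\\
\int\psi^2\log\frac{\psi^2}{\int\psi^2dm}\,dm\le4\tau\int|\nabla\psi|^2dm .
\label{eq-lsi}
\end{gather}
The last two inequalities are from \cite{heinnaber}. If moreover
$R\ge-1/\tau$ at time $t$, then
\begin{equation}
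\label{eq-density}
m\le C_n\tau^{-n/2}e^{-\W(g(t),m,\tau)}\,dV_{g(t)} .
\end{equation}
This is \cite[Theorem 7.1]{bamler1}, since the pointed Nash entropy is
at least $\W$. We call any pair $(m,\tau)$ that satisfies
(\ref{eq-var}), (\ref{eq-poincare}) and (\ref{eq-density})
{\it concentrated} for the given metric.

\begin{definition}
\label{def-close}
Let $T-\rho^2\le t_0<T$ and $\tau>0$. Let $m$ be a smooth positive
probability measure, and let $m_t$, $t\le t_0$, be the conjugate heat
flow of $g$ with $m_{t_0}=m$. The pair $(m,\tau)$ at time $t_0$ is
{\it $\rho$-close} to $z=(\nu_t)$ if $t_0+\tau\le T+\rho^2$ and
$d_t(m_t,\nu_t)\le\rho$ at $t=T-\rho^2$. A terminal point $(\nu'_t)$
of a perturbation $g'$ is $\rho$-close to $z$ if the pair
$(\nu'_{t_0},T'-t_0)$ is.
\end{definition}

We need the following part of the structure theory in \cite{bamler2}
and \cite[Section 2]{bamler3}; see also \cite{cmz,fangli}.

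\begin{theorem}[Bamler]
\label{thm-bamler}
Let $g_i(t)$, $t\in[-T_i,0)$, $T_i\to\infty$, be Ricci flows on closed
$n$-manifolds, with terminal points $(\nu^i_t)$ such that
$\W(g_i(t),\nu^i_t,|t|)\to\theta>-\infty$ for every $t<0$. Then a
subsequence $\mathbb F$-converges to a metric soliton. Its time $-1$
slice is a proper metric space $X$, the completion of a connected
Riemannian manifold $(\RR^n,g)$, and the following hold.
\begin{enumerate}
\item There is a smooth function $f$ on $\RR$ such that
$\nu=(4\pi)^{-n/2}e^{-f}dV$ is a probability measure and
$$\ric+\nabla^2f=\tfrac12g,\qquad R+|\nabla f|^2=f-\theta,\qquad R\ge0 .$$
\item The singular set $X\setminus\RR$ has Minkowski codimension at
least four. In particular, its $s$-neighbourhood has volume $O(s^3)$
within any bounded set.
\item The regular part of the limit is the self-similar Ricci flow
spacetime with slices $(\RR,|t|g,\nu)$. On its compact subsets the
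flows and the densities converge smoothly, via time preserving
embeddings.
\item If $n=4$, then $X$ is a smooth orbifold with isolated
singularities, and it is a flat cone if it is Ricci flat.
\end{enumerate}
\end{theorem}

We call such an $X$ a {\it limit soliton}, and we measure
$\mathbb F$-distances on the time interval $[-1,0)$. The tangent flows
at $z$ are the limit solitons of $r_i^{-2}g(T+r_i^2t)$, $r_i\to0$. We
say that $X$ {\it splits} if there is a nonconstant function on $\RR$
with vanishing Hessian.

Let $H$ be the closure in $W^{1,2}(\nu)$ of the Lipschitz functions
with compact support in $\RR$. Put $p=f-\theta-\frac n2$,
$\Delta_f=\Delta-\nabla_{\nabla f}$, $\dv=e^f\mathrm{div}\,e^{-f}$ and
$L=\Delta_f+2\rem$. For a smooth symmetric $2$-tensor $h$ with compact
support in $\RR$, for $\psi\in H$ with $\int\psi\,d\nu=0$ and for
$s\in\mathbb R$, let
\begin{align*}
Q(h,\psi,s)={}&\int\Big[\frac14\langle Lh,h\rangle+\frac12|\dv h|^2
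-\frac s2\,\mathrm{tr}\,h+\frac n4s^2\Big]d\nu\\
&+\int\big[2\psi(\dv\dv h-sp)+4|\nabla\psi|^2-2\psi^2\big]d\nu .
\end{align*}
This is the quadratic term of $\W(g+h,(1+\psi)^2\nu,1+s)$ after the
measure is normalized.

\begin{definition}
Let $\N(h)=\inf_{\psi,s}Q(h,\psi,s)$. The soliton is {\it linearly
stable} if $\N(h)\le0$ for all such $h$, and {\it linearly unstable}
otherwise.
\end{definition}

On a smooth compact soliton, $2\N$ is the second variation of
Perelman's $\nu$-entropy, so this agrees with the notion in
\cite{chi,caozhu}.

\end{section}

\begin{section}{Perturbing away the unstable solitons}

\begin{definition}
A limit soliton is {\it centered} if it does not split and is not
Ricci flat.
\end{definition}

\begin{subsection}{Analysis on the limit solitons}

\begin{lemma}
\label{lem-basic}
Every limit soliton has the following properties.
\begin{enumerate}
\item There are Lipschitz functions $0\le\chi_j\le1$ with compact
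support in $\RR$, eventually equal to $1$ on each compact subset, such
that $\int|\nabla\chi_j|^2dm\to0$ for every finite measure
$m\le C\,dV$. In particular, bounded Lipschitz functions lie in $H$.
\item Inequalities (\ref{eq-poincare}) and (\ref{eq-lsi}) hold on $H$
with $m=\nu$ and $\tau=1$, and $H$ embeds compactly in $L^2(\nu)$.
\item For $\psi\in H$ we have $\int|p|\psi^2d\nu\le C\|\psi\|_H^2$ and
\begin{equation}
\label{eq-F}
F(\psi):=\int\big(|2\nabla\psi-\psi\nabla f|^2+R\psi^2\big)d\nu
=\int\Big(4|\nabla\psi|^2+\Big(\frac n2-p\Big)\psi^2\Big)d\nu .
\end{equation}
\item $p\in H$, $\Delta_fp=-p$, $\int p\,d\nu=0$ and
$\int p^2d\nu=\frac n2-\int R\,d\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 1, multiply a cutoff between two concentric balls of radii
$j$ and $2j$ by a cutoff at distance $s_j$ from the singular set. On
the larger ball the second factor has Dirichlet energy $O(s_j)$, and
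we take $s_j$ small.

The inequalities in part 2 pass to the limit for compactly supported
functions, and they extend to $H$ by Fatou's lemma. By (\ref{eq-lsi}),
the squares of a bounded sequence in $H$ are uniformly integrable.
Together with the local Rellich theorem this gives compactness.

The soliton equations imply $2\Delta f-|\nabla f|^2+R=\frac n2-p$.
Integration by parts then gives (\ref{eq-F}) for compactly supported
$\psi$. Since $F\ge0$ and $p\ge-\frac n2$, the bound in part 3
follows, and both statements extend by density.

We have $|\nabla p|^2=p+\frac n2-R$, so $\sqrt{p+n/2}$ is Lipschitz.
Applying part 3 to the constant $1$, and then to the truncations of
$\sqrt{p+n/2}$, we get $p\in L^2(\nu)$. Thus $p$ is the limit in $H$
of its truncations. The equation $\Delta_fp=-p$ follows from the
soliton equations, and testing it with $1$ and with $p$ completes
part 4.
\end{proof}

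\begin{lemma}
\label{lem-centered}
Let $X$ be centered. Then $R>0$, and every function $u$ on $\RR$ with
$\nabla^2u=cg$, $c\in\mathbb R$, is constant. Moreover,
$Q(0,\psi,s)>0$ whenever $(\psi,s)\ne(0,0)$.
\end{lemma}

\begin{proof}
Positivity of $R$ follows from $\Delta_fR=R-2|\ric|^2$ and the strong
maximum principle. If $\nabla^2u=cg$, then $\nabla u$ is homothetic,
so $\langle\nabla R,\nabla u\rangle=-2cR$. Also $\ric(\nabla u)=0$, so
$\langle\nabla R,\nabla u\rangle=2\ric(\nabla f,\nabla u)=0$. Hence
$c=0$, and $u$ is constant because $X$ does not split.

Write $\psi=\psi'+\frac s2p$. Part 4 of Lemma \ref{lem-basic} gives
$$Q(0,\psi,s)=\int\big(4|\nabla\psi'|^2-2\psi'^2\big)d\nu
+\frac{s^2}2\int R\,d\nu .$$
It remains to show that the Poincar\'e inequality on $X$ is strict for
nonconstant functions.

Suppose it is not. Approximate an extremal function by compactly
supported ones, transplant these to the flows of Theorem
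\ref{thm-bamler} at time $-1$, subtract their means and solve the heat
equation. We get solutions $\psi_i$ of mean zero for which
$V_i(t)=\int\psi_i^2d\nu^i_t$ and
$E_i(t)=\int|\nabla\psi_i|^2d\nu^i_t$ satisfy
$$V_i(-1)\to1,\qquad E_i(-1)\to\tfrac12,\qquad V_i'=-2E_i,\qquad
E_i'=-2\int|\nabla^2\psi_i|^2d\nu^i_t .$$
By (\ref{eq-poincare}),
$$E_i(-\tfrac12)\ge V_i(-\tfrac12)\ge V_i(-1)-E_i(-1)\to\tfrac12 .$$
So there are times $t_i\in[-1,-\frac12]$ at which
$\int|\nabla^2\psi_i|^2d\nu^i_{t_i}\to0$, while
$V_i(t_i)\ge\frac12-o(1)$. A subsequence of $\psi_i(t_i)$ converges
locally in $L^2$ to a function on $\RR$ with vanishing Hessian. The
squares are uniformly integrable by (\ref{eq-lsi}), so the limit is
nonzero and has mean zero. Thus $X$ splits, a contradiction.
\end{proof}

\end{subsection}

\begin{subsection}{Convergence of the almost minimizers of $\W$}

We will show that a nearby pair $(m,\tau)$ whose entropy is not much
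larger than $\theta(z)$ must have almost the same center and scale as
$z$. For Theorem \ref{thm-compact} we have to let the flow vary as
well.

\begin{definition}
\label{def-admissible}
Let $g_i(t)$, $t\in[-T_i,0)$, be Ricci flows on closed connected
$n$-manifolds $M_i$ with terminal points $z_i=(\nu^i_t)$, and let
$1\le\rho_i=o(\sqrt{T_i})$. The sequence $(g_i,z_i,\rho_i)$ is
{\it admissible} if the following hold for some $\theta\in\mathbb R$.
\begin{enumerate}
\item[(a)] Both $\theta(z_i)$ and $\W(g_i(-T_i),\nu^i_{-T_i},T_i)$
tend to $\theta$.
\item[(b)] $\W(g_i(-T_i),m_{-T_i},T_i+a)\ge\theta-o(1)$, uniformly
over $|a|\le\rho_i^2$ and over conjugate heat flows with
$d_t(m_t,\nu^i_t)\le\rho_i$ at $t=-\rho_i^2$.
\item[(c)] For any $\sigma_i\in[1,\rho_i]$, all limit solitons of
$\sigma_i^{-2}g_i(\sigma_i^2t)$ are centered.
\end{enumerate}
\end{definition}

The maximum principle gives $R\ge-n/(2(t+T_i))$. So for large $i$,
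\begin{equation}
\label{eq-R}
R\ge-\frac1{2\rho_i^2}\qquad\text{for }t\ge-2 .
\end{equation}

\begin{remark}
\label{rem-admissible}
Conditions (a) and (b) are obtained by working close enough to the
singular time. Given one flow, a terminal point $z$ and $\eta>0$, fix
$s<T$ with $\W(g(s),\nu_s,T-s)>\theta(z)-\eta$. Suppose that
$d_t(m_t,\nu_t)\le\rho$ at $t=T-\rho^2$, and let $\rho\to0$. Then
$m_t\to\nu_t$ weakly at every fixed time, by monotonicity of $d_t$,
and hence smoothly, by parabolic regularity. Therefore
$\W(g(s),m_s,T-s+a)>\theta(z)-\eta$ for all such $m_t$ and all
$|a|\le\rho^2$, once $\rho$ is small. We then restrict the flow to
$[s,T)$.

In particular, suppose that all tangent flows at $z$ are centered and
that $r_i\le\bar\rho_i\to0$. Letting $s\to T$ slowly, we see that the
flows $r_i^{-2}g(T+r_i^2t)$ form an admissible sequence with
$\rho_i=\bar\rho_i/r_i$.
\end{remark}

\begin{claim}
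\label{claim-ac}
Let $m^i_t$ and $\nu^i_t$ be conjugate heat flows whose variances and
mutual distance at time $-1$ are bounded independently of $i$. If
$s<-1$ and $\nu^i_s(A_i)\to0$, then $m^i_s(A_i)\to0$.
\end{claim}

\begin{proof}
Let $v_i$ be the value at time $-1$ of the solution of the heat
equation that starts from the indicator function of $A_i$ at time $s$.
Then $\int v_i\,d\nu^i_{-1}=\nu^i_s(A_i)\to0$. Choose points $x_i$
about which both $m^i_{-1}$ and $\nu^i_{-1}$ have bounded second
moments. The functions $\Phi^{-1}(v_i)$ are uniformly Lipschitz, so
$v_i\to0$ uniformly on each ball $B(x_i,r)$. Therefore
$m^i_s(A_i)=\int v_i\,dm^i_{-1}\to0$.
\end{proof}

\begin{theorem}
\label{thm-almost}
Let an admissible sequence converge to $X$. Let $(m^i,\tau_i)$ be
pairs at time $-1$ that are $\rho_i$-close to $z_i$ and satisfy
$$\var(m^i)\le C\tau_i,\qquad
\limsup_{i\to\infty}\W(g_i(-1),m^i,\tau_i)\le\theta .$$
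Then $\tau_i\to1$, $d_t(m^i_t,\nu^i_t)\to0$ for every $t<-1$, and
$m^i\to\nu$ against test functions with compact support in $\RR$.
\end{theorem}

\begin{proof}
It is enough to prove this along a subsequence of any given
subsequence. Put $a_i=\tau_i-1$. By (b), the integral over
$[-T_i,-1]$ of the right hand side of (\ref{eq-mono}), formed with
$m^i_t$ and $a_i$, tends to zero.

Let $\sigma_i$ be the least $\sigma\in[1,\rho_i]$ such that
\begin{equation}
\label{eq-sigma}
|a_i|\le\sigma^2\qquad\text{and}\qquad
d_t(m^i_t,\nu^i_t)\le\sigma\ \text{ at }t=-\sigma^2 .
\end{equation}
It exists because $\rho_i$ has these properties. Rescale parabolically
so that $\sigma_i$ becomes $1$. Along a subsequence the flows converge
to a centered soliton, whose density we denote by $K$, and
$$-\sigma_i^{-2}\to t_*\in[-1,0],\qquad a_i/\sigma_i^2\to a\ge t_* .$$
The densities of $m^i_t$ are nonnegative solutions of a linear
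parabolic equation and have mass one. By interior estimates they
subconverge smoothly, on the regular part over $t<t_*$, to a solution
$v\ge0$ of the conjugate heat equation. At the rescaled time $-1$ the
variances and the distance of $m^i_t$ and $\nu^i_t$ are bounded.
Applying Claim \ref{claim-ac} to the complements of large compact
subsets of the regular part, we see that $v$ has mass one for every
$t<-1$.

Wherever $v>0$, the integrand of (\ref{eq-mono}) vanishes in the
limit. Subtracting the soliton equation for $K$ gives
$$\nabla^2\log\frac vK=\Big(\frac1{2|t|}-\frac1{2(a-t)}\Big)g_t .$$
Thus $\log(v/K)$ stays bounded along paths of finite length in a time
slice. As the slices are connected, on each of them either $v\equiv0$
or $v>0$. In the second case, which occurs for $t<-1$, Lemma
\ref{lem-centered} shows that $a=0$ and that $v/K$ is constant on the
slice. So $v/K$ is a function of $t$ alone. Since $v$ and $K$ solve
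the same equation, this function is constant, and $v=K$ for all
$t<t_*$.

It follows that $m^i_t-\nu^i_t\to0$ in total variation, locally
uniformly in $t<t_*$. The variances are bounded, so also
$d_t(m^i_t,\nu^i_t)\to0$. If $\sigma_i\ge4$ for infinitely many $i$,
then $t_*>-\frac14$, and $\sigma_i/2$ satisfies (\ref{eq-sigma}) for
large such $i$. This contradicts the choice of $\sigma_i$.

Hence $\sigma_i$ is bounded. In the original scale, $a_i\to0$ and the
convergence above holds for every $t<-1$. Finally, let $\zeta$ be
smooth with compact support in the regular spacetime. Then
$\frac d{dt}\int\zeta\,dm^i_t=\int(\partial_t-\Delta)\zeta\,dm^i_t$
is bounded uniformly in $i$, and letting $t\nearrow-1$ proves the last
assertion.
\end{proof}

\end{subsection}

\begin{subsection}{A second order estimate for $\W$}

In this subsection $X$ is centered, $h$ is a fixed tensor with
$\N(h)>0$, and all integrals are taken with respect to $\nu$. Put
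$g_\delta=g+\delta h$, $f_\delta=f+\log(dV_{g_\delta}/dV_g)$ and
$$w_{\delta,\tau}=\tau\big(2\Delta f_\delta-|\nabla f_\delta|^2+R\big)_{g_\delta}
+f_\delta-\frac n2\log\tau-n .$$
For $\phi\in H$ with $\int\phi^2=1$, the integration by parts that
gave (\ref{eq-F}) also gives
\begin{equation}
\label{eq-phi}
\W(g_\delta,\phi^2\nu,\tau)=4\tau\int|\nabla\phi|^2_{g_\delta}
-\int\phi^2\log\phi^2+\int w_{\delta,\tau}\,\phi^2 .
\end{equation}
Write $\tau=1+s$. The usual variation formulas with a fixed measure
\cite{perelman,caozhu} give
\begin{gather}
w_{\delta,\tau}=\theta+\ell+O(\delta^2+s^2),\qquad
\ell=\delta\,\dv\dv h-sp,\label{eq-w1}\\
\int w_{\delta,\tau}=\theta+Q(\delta h,0,s)+o(\delta^2+s^2).\label{eq-w2}
\end{gather}
The remainder in (\ref{eq-w1}) is uniform on $\RR$, because
$w_{\delta,\tau}=\theta-sp+\frac n2(s-\log(1+s))$ outside the support
of $h$. For (\ref{eq-w2}) one uses $\int p=0$ and differentiates
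$$\partial_\delta\int w_{\delta,\tau}=\int\big\langle h,\tfrac12g_\delta
-\tau(\ric+\nabla^2f_\delta)\big\rangle_{g_\delta}$$
once more.

The expansion in $\phi$ needs care, since the logarithmic Sobolev
inequality leaves no room for errors where $\phi$ is large. An upper
bound for the density will make up for that.

\begin{theorem}
\label{thm-second}
For every $A<\infty$ there are $c,\eta>0$ with the following property.
Let $\phi\in H$ be nonnegative, with $\int\phi^2=1$ and
$\phi^2\nu\le A\,dV$. If $0<\delta<\eta$, $|\tau-1|<\eta$ and
$\|\phi-1\|_{L^2}<\eta$, then
$$\W(g_\delta,\phi^2\nu,\tau)\ge\theta+2c\delta^2 .$$
\end{theorem}

\begin{proof}
Otherwise there is a sequence, whose index we omit, with $\delta\to0$,
$s\to0$, $\phi\to1$ in $L^2$ and $\W\le\theta+o(\delta^2)$. Set
$$\xi=\min(\phi,2)-1,\qquad v=(\phi-2)_+,\qquad\mu=\int v^2,\qquad
\epsilon^2=\delta^2+s^2+\int\xi^2+\mu .$$
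Then $\epsilon\to0$, $|\xi|\le1$,
$|\nabla\phi|^2_{g_\delta}=|\nabla\xi|^2_{g_\delta}+|\nabla v|^2_{g_\delta}$
and
\begin{equation}
\label{eq-split}
\phi^2-1=2\xi+\xi^2+4v+v^2 .
\end{equation}

We first estimate the terms that involve $v$. Let
$D_v=\int(4|\nabla v|^2-v^2\log v^2)$. By (\ref{eq-lsi}),
$D_v\ge\mu\log\frac1\mu$. The density bound gives $\log v^2\le p+C$,
so (\ref{eq-F}) also yields $D_v\ge F(v)-C\mu$. Again by (\ref{eq-F}),
both $|\int(4|\nabla v|^2-pv^2)|$ and the integral of $|\nabla v|^2$
over the support of $h$ are at most $C(F(v)+\mu)$. Therefore
\begin{align}
\int\big(4\tau|\nabla v|^2_{g_\delta}-v^2\log v^2+\ell v^2\big)
&\ge D_v-C(\delta+|s|)(F(v)+\mu)\nonumber\\
&\ge\frac12\mu\log\frac1\mu-C\mu .\label{eq-tail}
\end{align}

Next, we have the pointwise inequality
\begin{equation}
\label{eq-ent}
\phi^2\log\phi^2-\phi^2+1\le2\xi^2+v^2\log v^2+C(|\xi|^3+v^2).
\end{equation}
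Where $\phi\le2$ this is Taylor's formula. Where $\phi>2$ we have
$\xi=1$, and it follows from
$(2+v)^2\log(2+v)^2-v^2\log v^2\le C(1+v^2)$. By Lemma \ref{lem-basic}
we also have
$$\int|\ell|\xi^2\le C\epsilon\|\xi\|_H^2,\qquad
\int|\ell|v\le C\epsilon\sqrt\mu .$$
Write the last term of (\ref{eq-phi}) as
$\int w_{\delta,\tau}+\int(w_{\delta,\tau}-\theta)(\phi^2-1)$. The
remainder in (\ref{eq-w1}) contributes $o(\epsilon^2)$, since
$\phi^2\to1$ in $L^1$. Combining (\ref{eq-phi})--(\ref{eq-ent}) we get
\begin{align}
o(\epsilon^2)\ge{}&Q(\delta h,0,s)+(4-o(1))\int|\nabla\xi|^2-2\int\xi^2
+2\int\ell\xi\nonumber\\
&+\frac12\mu\log\frac1\mu-C\Big(\int|\xi|^3+\mu+\epsilon\sqrt\mu\Big).
\label{eq-total}
\end{align}

In particular $\int|\nabla\xi|^2+\mu\log\frac1\mu\le C\epsilon^2$. So
$\xi/\epsilon$ is bounded in $H$ and $\mu=o(\epsilon^2)$. Along a
subsequence,
$$(\delta,s,\xi)/\epsilon\to(\bar\delta,\bar s,\psi),\qquad
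\bar\delta^2+\bar s^2+\int\psi^2=1,$$
where $\xi/\epsilon$ converges weakly in $H$ and strongly in $L^2$.
Since $|\xi|\le1$ and $\xi\to0$ in measure, the strong convergence
gives $\int|\xi|^3=o(\epsilon^2)$. Integrating (\ref{eq-split}) and
dividing by $\epsilon$ gives $\int\psi=0$.

Now divide (\ref{eq-total}) by $\epsilon^2$. In the limit,
$Q(\bar\delta h,\psi,\bar s)\le0$. If $\bar\delta\ne0$ this
contradicts $\N(h)>0$, and if $\bar\delta=0$ it contradicts Lemma
\ref{lem-centered}.
\end{proof}

\end{subsection}

\begin{subsection}{Entropy of the perturbed flow}

Let an admissible sequence converge to $X$, and let $h$ be smooth with
compact support in $\RR$. We transplant $h$ to a tensor $h_i$ on $M_i$
and put
$$g_{i,\delta}=g_i(-1)+\delta h_i .$$
Since $R>0$ on $\RR$, for small $\delta$ and large $i$ the scalar
curvatures of $g_i(-1)$ and $g_{i,\delta}$ have a uniform positive
lower bound on the support of $h_i$. In particular $g_{i,\delta}$
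satisfies the bound in (\ref{eq-R}).

\begin{lemma}
\label{lem-compare}
There are $C_1,C_2$ such that for small $\delta$, large $i$, all $m$
and all $\tau\le2\rho_i^2$,
$$\W(g_i(-1),m,(1-C_1\delta)\tau)\le\W(g_{i,\delta},m,\tau)+C_2\delta .$$
Consequently $\W(g_{i,\delta},m,\tau)\ge\theta-1$ if $(m,\tau)$ is
$\rho_i$-close to $z_i$.
\end{lemma}

\begin{proof}
Let $m=u^2dV_{g_i(-1)}$ and $\mathcal F=\int(4|\nabla u|^2+Ru^2)dV$.
When the metric is changed and $m$ is kept fixed, the term
$\int u^2\log u^2dV$ changes by at most $C\delta$, and $\mathcal F$
changes by at most
$$C\delta\int_{\mathrm{supp}\,h_i}(|\nabla u|^2+u^2)dV
\le C_1\delta\Big(\mathcal F+\frac1\tau\Big).$$
Here we used the lower bound for $R$ on the support and
(\ref{eq-R}). The inequality now follows from (\ref{eq-W}). The last
statement follows from (b) and monotonicity.
\end{proof}

\begin{theorem}
\label{thm-gain}
Assume that $\N(h)>0$. There are $c,\delta_0>0$ such that for
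$0<\delta<\delta_0$ and $i\ge i(\delta)$, every pair $(m,\tau)$ at
time $-1$ that is concentrated for $g_{i,\delta}$ and $\rho_i$-close
to $z_i$ satisfies
$$\W(g_{i,\delta},m,\tau)\ge\theta+c\delta^2 .$$
\end{theorem}

\begin{proof}
By Lemma \ref{lem-compare} and (\ref{eq-density}), there is
$A=A(n,\theta)$ such that $m\le A\,dV$ for all such pairs with
$\tau\ge\frac12$, with respect to either metric. Take $c$ from Theorem
\ref{thm-second}. Suppose that there are arbitrarily small $\delta$
for which the assertion fails for infinitely many $i$. Let
$(m_{i,\delta},\tau_{i,\delta})$ be pairs that violate it.

\begin{step}
{\it Passage to the limit.} Along any sequence of these pairs with
$\delta\to0$ and $i\to\infty$, Lemma \ref{lem-compare} allows us to
apply Theorem \ref{thm-almost}. Hence $\tau_{i,\delta}\to1$ and
$m_{i,\delta}\to\nu$. So for small $\delta$ and large $i$ the density
$u_{i,\delta}^2$ of $m_{i,\delta}$ is at most $A$. Then (\ref{eq-W})
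and (\ref{eq-R}) bound $\int|\nabla u_{i,\delta}|^2dV$ uniformly.

Fix $\delta$ and let $i\to\infty$ along a subsequence. We get a number
$\tau_\delta$ and a measure $m_\delta=\phi_\delta^2\nu\le A\,dV$ on
$\RR$. The square root of its density is the weak
$W^{1,2}_{\rm loc}$ limit of $u_{i,\delta}$, and has Dirichlet energy
bounded independently of $\delta$. By a diagonal argument,
$\tau_\delta\to1$ and $m_\delta\to\nu$ against compactly supported
functions as $\delta\to0$.
\end{step}

\begin{step}
{\it No mass is lost.} The mass $\lambda\le1$ of $m_\delta$ is
positive for small $\delta$. Inequality (\ref{eq-poincare}) passes to
$m_\delta$ for compactly supported Lipschitz functions. Applying it to
the cutoffs $\chi_j$ gives $\lambda-\lambda^2\le0$, so $\lambda=1$.
Together with the local Rellich theorem, this shows that
$\phi_\delta\to1$ in $L^2(\nu)$ as $\delta\to0$.

The same cutoffs extend (\ref{eq-poincare}) to bounded Lipschitz
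functions. Applying it to the truncations of $\sqrt{f-\theta}$ gives
$\int(f-\theta)\,dm_\delta<\infty$, and therefore
$\int|\nabla f|^2dm_\delta<\infty$. Hence
$\nabla\phi_\delta\in L^2(\nu)$. Then
$\chi_j\phi_\delta\to\phi_\delta$ in $W^{1,2}(\nu)$, so
$\phi_\delta\in H$.
\end{step}

\begin{step}
{\it The contradiction.} The integrand in (\ref{eq-W}) for
$(g_{i,\delta},m_{i,\delta},\tau_{i,\delta})$ is at least
$-Cu_{i,\delta}^2$. Its integral over a compact subset of $\RR$ is
lower semicontinuous as $i\to\infty$. By the previous step, the
complement of a large compact subset has small mass. Therefore
$$\W(g_\delta,m_\delta,\tau_\delta)\le\theta+c\delta^2 .$$
For small $\delta$ this contradicts Theorem \ref{thm-second}.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $g_i(t)=r_i^{-2}g(T+r_i^2t)$ converge to a linearly unstable
tangent flow $X$. Choose $h$ with $\N(h)>0$ and put
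$\theta=\theta(z)$.

We claim that there are $\rho,\delta_1>0$ and $i_1$ with the following
property. If $\delta<\delta_1$, $i\ge i_1$, and $(m,\tau)$ is
concentrated for $g_{i,\delta}$, is $(\rho/r_i)$-close to $z$ and has
$\W(g_{i,\delta},m,\tau)\le\theta+\delta$, then $(m,\tau)$ is
$2$-close to $z$. Here closeness is measured in the rescaled flow.
Otherwise there would be counterexamples with $\rho\to0$,
$\delta\to0$ and $2r_i\le\rho$. By Remark \ref{rem-admissible} they
form an admissible sequence. Lemma \ref{lem-compare} and Theorem
\ref{thm-almost} then give $\tau\to1$ and
$d_{-4}(m_{-4},\nu^i_{-4})\to0$, so the pairs are eventually
$2$-close. This proves the claim.

Apply Theorem \ref{thm-gain} to the admissible sequence $(g_i,z,2)$.
Together with the claim, it shows that for small $\delta$ and
$i\ge i(\delta)$,
\begin{equation}
\label{eq-final}
\W(g_{i,\delta},m,\tau)\ge\theta+c\delta^2
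\end{equation}
for all concentrated pairs that are $(\rho/r_i)$-close to $z$. We may
take $\rho$ so small that $R\ge-1/(2\rho^2)$ along the original flow.

Given $\epsilon$, choose $\delta$ small and then $i$ large. The flow
$g'$ that starts from $r_i^2g_{i,\delta}$ at time $t_0=T-r_i^2$ is an
$\epsilon$-perturbation of $g$. Let $z'=(\nu'_t)$ be a terminal point
of $g'$ that is $\rho$-close to $z$. Then $T'-t_0\le2\rho^2$, so the
pair $(\nu'_{t_0},T'-t_0)$ is concentrated for $g'(t_0)$. By
monotonicity, scale invariance and (\ref{eq-final}),
$$\theta(z')\ge\W(g'(t_0),\nu'_{t_0},T'-t_0)\ge\theta+c\delta^2 .$$
This completes the proof.
\end{proof}

\begin{remark}
Estimate (\ref{eq-final}) is a property of the single metric
$g'(t_0)$, and it covers base times up to $T+\rho^2$. It does not
depend on whether a singularity elsewhere stops the perturbed flow
earlier.
\end{remark}

\end{subsection}

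\begin{subsection}{The solitons that remain}

\begin{proof}[Proof of Theorem \ref{thm-four}]
By Theorem \ref{thm-main} it suffices to list the four dimensional
limit solitons that are not centered. The Ricci flat ones are flat
cones. If $X$ splits, it has no singular points, since a nonzero
parallel vector field would give a vector fixed by the group of an
isolated orbifold point. So $X$ is the product of a line and a
complete three dimensional shrinker. The latter is $\mathbb R^3$ or a
quotient of $S^3$ or $S^2\times\mathbb R$, by \cite{ccz}.
\end{proof}

\begin{lemma}
\label{lem-compactcentered}
A compact limit soliton is centered.
\end{lemma}

\begin{proof}
By part 1 of Lemma \ref{lem-basic}, $\int\Delta_fw\,d\nu=0$ for
Lipschitz functions $w$ with $\Delta_fw$ bounded. Suppose that
$\nabla^2u=0$ and $|\nabla u|=1$. Then $\ric(\nabla u)=0$, so
$\Delta_fu=-u/2$ after adding a constant to $u$. Taking $w=u^{2k}$
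gives $\int u^{2k}d\nu=2(2k-1)\int u^{2k-2}d\nu$ for all $k$, which is
impossible for a bounded function. If $X$ is Ricci flat, then
$b=f-\theta$ satisfies $|\nabla b|^2=b$ and $\Delta_fb=\frac n2-b$.
This gives $\int b^kd\nu=(\frac n2+k-1)\int b^{k-1}d\nu$, which is
impossible for the same reason.
\end{proof}

\begin{lemma}
\label{lem-whole}
Let an admissible sequence with $\rho_i\to\infty$ converge to a
compact $X$, and let $h$ be as in the previous subsection. There is
$C$ such that the following hold for small $\delta$ and large $i$.
\begin{enumerate}
\item Every conjugate heat flow $m_t$, $t\le-1$, satisfies
$d_{-2}(m_{-2},\nu^i_{-2})\le C$.
\item The Ricci flow starting from $g_{i,\delta}$ exists for a time at
most $C$, and all its terminal points are $\rho_i$-close to $z_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f$ is bounded, $X$ has finite volume. Let $A=C_ne^{1-\theta}$.
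On the time $-2$ slice choose a cutoff $\zeta=\chi_j$ with
$$\int\zeta\,d\nu>\frac12,\qquad
A\int\big(\zeta(1-\zeta)+2|\nabla\zeta|^2\big)dV<\frac14 ,$$
and transplant it to $M_i$. Let $m^x$ be the measure at time $-2$ of
the conjugate heat kernel based at $(x,-1)$, and let
$\lambda(x)=\int\zeta\,dm^x$.

If $\lambda(x)\ge\frac12$, then $m^x$ and $\nu^i_{-2}$ both give mass
at least $\frac12$ to a set of bounded diameter. By (\ref{eq-var})
their distance is at most some $C$, which is less than $\rho_i$ for
large $i$. Then (b), monotonicity and (\ref{eq-density}) give
$m^x\le A\,dV$. If $\lambda(x)=\frac12$, then (\ref{eq-poincare})
reads
$$\frac14-\int\zeta(1-\zeta)\,dm^x\le2\int|\nabla\zeta|^2dm^x,$$
contrary to the choice of $\zeta$. So $\lambda$ omits the value
$\frac12$. We have
$\int\lambda\,d\nu^i_{-1}=\int\zeta\,d\nu^i_{-2}>\frac12$ and $M_i$ is
connected, so $\lambda>\frac12$ everywhere. Any $m_{-2}$ is an average
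of the measures $m^x$. This proves part 1, and also
$\int\zeta\,dm_{-2}>\frac12$.

Fix $\tau$, and suppose that the perturbed flow exists up to time
$-1+\tau$. Let $m$ be the measure at time $-1$ of a conjugate heat
kernel based at that time. For large $i$ the pair $(m,\tau)$ is
concentrated, and it is $\rho_i$-close to $z_i$ by part 1. Lemma
\ref{lem-compare} and (\ref{eq-density}) give $m\le C\tau^{-n/2}dV$.
By the maximum principle and (\ref{eq-R}), a bound of the same form
holds for $m_{-2}$. Hence $\frac12\le C\tau^{-n/2}\vol(X)$, which
bounds $\tau$. Part 2 follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-compact}]
Consider a flow with a finite singular time for which both
alternatives fail. Its tangent flows have diameter at most $D$, so
they are compact and hence centered. Apply part 1 of Lemma
\ref{lem-whole} to its rescalings. By monotonicity of $d_t$, any two
terminal points coincide. Denote the entropy of the unique terminal
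point by $\theta(g)$.

One of the tangent flows is not within distance $\epsilon$ of any
stable limit soliton, and in particular it is unstable. By Theorem
\ref{thm-gain} and Lemma \ref{lem-whole}, there is an
$\epsilon$-perturbation with a finite singular time whose {\it gain}
$\inf_{z'}\theta(z')-\theta(g)$ is positive. Let
$\gamma(g)\le-\theta(g)$ be the supremum of the gains of all
$\epsilon$-perturbations with a finite singular time. Replace $g$ by
one whose gain is at least $\gamma(g)/2$, and repeat.

Suppose that this produces an infinite sequence of flows $g^j$.
Entropies are nonpositive, so $\theta(g^j)$ increases to a limit
$\theta$ and $\gamma(g^j)\to0$. Let $X_j$ be a tangent flow of $g^j$
that is not within distance $\epsilon$ of any stable limit soliton.
Choose a rescaling $g_j$ of $g^j$ within distance $1/j$ of $X_j$. By
Remark \ref{rem-admissible}, we can take its scale so small that (a)
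and (b) hold with $\rho_j=j$, and that the diameter bound holds on all
of $[-T_j,0)$. Then (c) follows from Lemma \ref{lem-compactcentered}.

A subsequence of $g_j$ converges to a compact limit soliton $X$, and
the $X_j$ converge to $X$ as well. By the choice of $X_j$, the soliton
$X$ is linearly unstable. For a fixed small $\delta$, Theorem
\ref{thm-gain} and Lemma \ref{lem-whole} now give
$$\gamma(g^j)\ge\theta+c\delta^2-\theta(g^j)\ge c\delta^2$$
for large $j$ in the subsequence. This is a contradiction.
\end{proof}

Stability also restricts the singular points of a soliton.

\begin{remark}
Let $X$ be centered, of dimension $5\le n\le9$. Suppose that
rescalings of $X$ at some point converge, smoothly away from the
vertex, to the Ricci flat cone $dr^2+r^2(g_1+g_2)$ over
$S^a\times S^b$, with $a,b\ge2$. Then $X$ is linearly unstable.

Indeed, Lemma \ref{lem-centered} and the compactness of
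$H\subset L^2$ give $Q(0,\psi,s)\ge c(\|\psi\|_H^2+s^2)$. Hence
$$\N(h)\ge\frac14\int\langle Lh,h\rangle\,d\nu
-C\int\big(|\dv h|^2+|h|^2\big)d\nu .$$
On the cone, $h=\eta(r)r^2(bg_1-ag_2)$ is divergence free, and
$\Delta+2\rem$ acts on $\eta$ as $\Delta+2(n-2)r^{-2}$; compare
\cite{hhs}. For $n\le9$ the number $2(n-2)$ exceeds the Hardy constant
$(n-2)^2/4$, so the quadratic form of this operator is positive on
some compactly supported $\eta$. Transplant this $h$ to $X$ at a small
scale $\lambda$. The first integral above is at least
$c\lambda^{n-2}$, and the second is $o(\lambda^{n-2})$. So $\N(h)>0$.
\end{remark}

We have shown that unstable centered solitons can be avoided, whatever
the flow does near their singular sets and at their infinity. It
remains to move the perturbation back to the initial time. In
dimensions five and higher, it also remains to treat Ricci flat cones
and products of unstable solitons with Euclidean spaces.

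\end{subsection}

\end{section}

\end{document}
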